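# The energy stability limit of a shear flow is never sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** The energy method proves that a laminar flow attracts all perturbations below a Reynolds number $R_E$. For three-dimensional Couette, channel and pipe flow this has been the best known range of global stability since the 1960s. We prove that the range extends strictly beyond $R_E$. The result holds for every parallel shear flow in a layer or in a duct of arbitrary cross-section, and for every non-rigid Taylor–Couette–Poiseuille flow. Up to $R_E+\varepsilon_0$, all Leray–Hopf solutions decay exponentially, whatever their initial size. The margin $\varepsilon_0$ and the decay constants are independent of the spatial periods, which may be infinite.

## 1. Introduction

### 1.1 Setting

The fluid occupies $\Omega=G\times\Sigma$, of dimension $n\in\{2,3\}$. Here $G$ is a product of $d$ factors, $1\le d<n$, each a line or a circle of arbitrary length. The cross-section $\Sigma\subset\mathbb R^{n-d}$ is a bounded connected Lipschitz domain. We write $(x,y)\in G\times\Sigma$ and split vectors accordingly as $u=(u_\parallel,u_\perp)$. Functions on $G$ are also viewed as functions on $\mathbb R^d$.

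We consider two classes of base flows.

* **(P) Parallel flows.** $U=W(y)e_1$, with $W$ Lipschitz and nonconstant. This includes plane Couette and plane Poiseuille flow in two and three dimensions, pipe flow, and flow in a rectangular duct.
* **(S) Spiral flows.** $d=1$, $\Sigma$ is an annulus $r_1<r<r_2$, and $U=W(r)e_1+(\alpha r+\beta/r)e_\theta$, with $W$ analytic on $[r_1,r_2]$. We exclude rigid motions: either $\beta\ne0$ or $W$ is nonconstant. This includes Taylor–Couette and Taylor–Couette–Poiseuille flow at every radius ratio.

A perturbation $u$ of the steady flow $RU$ satisfies
$$
\partial_tu+u\cdot\nabla u+R(U\cdot\nabla u+u\cdot\nabla U)+\nabla p=\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{1}
$$

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product of $L^2(\Omega)$. Let $V$ be the space of divergence-free fields in $H^1_0(\Omega)$. When $d=1$ we also require $\int_\Sigma u_1\,dy=0$, so the flux is prescribed. Write $u\cdot\nabla U=Su+Au$, with $S(y)$ symmetric and $A(y)$ antisymmetric.

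A *Leray–Hopf solution* is a function $u\in C_w([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);V)$ that satisfies (1) weakly against fields $\varphi\in V$, and satisfies
$$
\|u(t)\|^2+2\int_s^t\big(\|\nabla u\|^2+R\langle Su,u\rangle\big)\le\|u(s)\|^2\qquad\text{for all }t\ge s, \tag{2}
$$
for $s=0$ and almost every $s>0$. If $G$ is a torus, we only use test fields with $\int_\Omega\varphi_\parallel=0$. In the three-dimensional layer, either the flux or the mean pressure gradient may therefore be prescribed. We assume neither regularity nor uniqueness.

For a torus $G$, define the energy limits by
$$
\frac1{R_E(G)}=\sup_{0\ne u\in V}\frac{-\langle Su,u\rangle}{\|\nabla u\|^2},\qquad R_E=\inf_{G\text{ torus}}R_E(G).
$$
They are positive and finite. For $R>R_E(G)$ some perturbations initially gain energy. The *global stability limit* $R_{\rm gl}(G)$ is the supremum of those $R$ such that, at every Reynolds number in $[0,R]$, all Leray–Hopf solutions tend to zero. The energy method gives $R_{\rm gl}(G)\ge R_E(G)$.

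### 1.2 Previous results

The energy method is due to Reynolds, Orr and Serrin [16]. In three dimensions it gives $R_E\approx82.6$ for plane Couette flow [10], based on the full gap and velocity difference. In the usual normalizations it gives $49.6$ for plane Poiseuille flow and $81.5$ for pipe flow [11]. The true limits are believed to be much larger, about $511$ for Couette flow (see [3]). Known results above $R_E$ are of three kinds.

* **Restricted perturbations.** Weighted energies apply to perturbations that are invariant in one direction [12]. Other results require small data, for example those of Kaiser, Tilgner and von Wahl [13] and of Chen, Wei and Zhang [2].
* **A general method.** Goulart and Chernyshenko [8] introduced polynomial Lyapunov functionals. Their existence result beyond the energy limit *assumes* that the flow remains globally stable there.
* **Two-dimensional flows at given periods.** Fuentes, Goluskin and Chernyshenko [6] computed such functionals for 2D Couette flow. Iligaray, Aballay and Fuentes [9] treated 2D Poiseuille flow, gaining 22% at the critical period. Darrow, Carlson and Goluskin [3] gave a largely analytical construction for both flows, gaining up to 15% for Couette flow. All three works use numerical computation. The authors of [9] note that their method cannot give period-independent improvements, and they leave three-dimensional flows for future work.

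To my knowledge, no improvement on $R_E$ was known for the fully three-dimensional problems. No improvement uniform in the period was known for these no-slip flows even in two dimensions.

### 1.3 Results

**Theorem.** *Let $U$ be of type* (P) *or* (S). *There are $\varepsilon_0,c,C>0$, depending only on $U$ and $\Sigma$, with the following property. For every $G$, every $R\in[0,R_E+\varepsilon_0]$, every Leray–Hopf solution and every $t\ge0$,*
$$
\|u(t)\|\le Ce^{-ct}\|u(0)\|,\qquad \|u(t)\|\le\big(1+C(R-R_E)_+\big)\|u(0)\|. \tag{3}
$$
*For a fixed torus $G$ the same holds with $R_E(G)$ in place of $R_E$, with constants that also depend on $G$. In particular,*
$$
\inf_G R_{\rm gl}(G)>R_E,\qquad\text{and}\qquad R_{\rm gl}(G)>R_E(G)\ \text{ for every torus }G.
$$

The proof also excludes coherent states that are neither periodic nor localized.

**Corollary.** *Let $G=\mathbb R$ and $0\le R\le R_E+\varepsilon_0$. Let $u(x-c't,y)$, with $c'\in\mathbb R$, be a weak solution of* (1) *with zero flux and $\sup_j\|\nabla u\|_{L^2((j,j+1)\times\Sigma)}<\infty$. Then $u=0$.*

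Some constants in the proof come from compactness in the linear problem, and I do not compute a numerical value of $\varepsilon_0$. The theorem therefore does not replace the numerical bounds of [3, 6, 9] at the two-dimensional periods they treat.

### 1.4 The idea

The strategy comes from Ma and Wang's study of Taylor–Couette–Poiseuille flow [15, Theorems 3.6 and 3.9]. They work exactly at the critical parameter of a symmetric problem, where the energy is only non-increasing. The base flow still attracts everything there, because the dynamics pushes solutions off the critical mode. They then treat nearby problems as perturbations of this one.

We apply this strategy at the energy limit of a shear flow. Their argument uses a compact attractor, which is not available uniformly in the size of the domain. We replace it by an inequality (Proposition 6): over a fixed time interval, every solution at $R_E$ dissipates a fixed fraction of its energy.

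To prove the inequality, we split $G$ according to the local amplitude of the solution.

* Where the amplitude is small, the linear dynamics moves the solution off the critical modes. We detect this with a finite-range analogue of the compensating functions of Shizuta and Kawashima [17].
* Where the amplitude is large, the Reynolds stress drives a mean flow. We detect this with a background field in the sense of Hopf and of Doering and Constantin [4], localized to a set that depends on the solution.

The same two mechanisms, without localization, underlie the Lyapunov functionals of [3, 8].

## 2. The critical modes

We prove both parts of the theorem together. For the first part, put $R_*=R_E$ and $\Lambda=\mathbb R^d$, and let $G$ be arbitrary. For the second, put $R_*=R_E(G)$ and let $\Lambda$ be the lattice of wavenumbers of $G$. Constants $C$ depend only on $U,\Sigma,\Lambda$. Any further dependence is shown by subscripts.

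Define
$$
a(u,v)=\langle\nabla u,\nabla v\rangle+R_*\langle Su,v\rangle,\qquad D(u)=a(u,u),\qquad J=U\cdot\nabla+A .
$$
The operator $J$ is antisymmetric.

Under the Fourier transform in $x$, $\nabla$ becomes $\nabla_k=(ik,\nabla_y)$, and $a,D,J$ become $a_k,D_k,J_k$. They act on
$$
V_k=\{v\in H^1_0(\Sigma;\mathbb C^n):\nabla_k\cdot v=0\},
$$
where we also require $\int_\Sigma v_1=0$ if $d=1$. The inner product $\langle\cdot,\cdot\rangle_\Sigma$ of $L^2(\Sigma)$ is linear in its first argument.

Every $k\in\mathbb R^d$ is a wavenumber of some torus. So in both cases the definition of $R_*$ gives $D_k\ge0$ for all $k\in\Lambda$, and hence $D\ge0$ on $V$. The Cauchy–Schwarz and Poincaré inequalities give, for $u,v\in V$,
$$
|a(u,v)|\le CD(u)^{1/2}\|\nabla v\|,\qquad D(u)\le C\|\nabla u\|^2,\qquad \|\nabla u\|^2\le D(u)+C\|u\|^2. \tag{4}
$$

We use two standard facts [7, Chapter III], [18, Chapter I].

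* **Bogovskii's operator.** There is a bounded linear map $\mathfrak B$ from the mean-zero functions in $L^2(\Sigma)$ to $H^1_0(\Sigma)^{n-d}$ with $\operatorname{div}_y\mathfrak Bf=f$. It preserves $C_c^\infty$.
* **De Rham's theorem.** A distribution that annihilates all divergence-free test fields is a gradient. On $\Sigma$, a distribution whose gradient is in $L^2$ belongs to $H^1$.

For $k\in\Lambda$ let $N_k=\{v\in V_k:D_k(v)=0\}$. This is the null space of the form $a_k$. Set
$$
K=\{k\in\Lambda:N_k\ne0\},\qquad \mathcal N=\{(k,v):k\in K,\ v\in N_k,\ \|v\|_\Sigma=1\}.
$$

**Lemma 1.**

(a) *Let $k_j\in\Lambda$, $v_j\in V_{k_j}$, $\|v_j\|_\Sigma=1$ and $D_{k_j}(v_j)\to0$. Then a subsequence of $(k_j,v_j)$ converges in $\mathbb R^d\times L^2(\Sigma)$ to a point of $\mathcal N$. In particular $\mathcal N$ and $K$ are compact, and each $N_k$ is finite-dimensional.*

(b) *If $d=1$, then $K$ is finite.*

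(c) *If $d=2$, there is $k_0>0$ such that $D_k(v)\ge\frac12\|\nabla_kv\|_\Sigma^2$ for $|k|\le k_0$. Hence $0\notin K$, and the projection $u^\flat$ of $u\in V$ onto $|k|\le k_0$ satisfies $\|\nabla u^\flat\|^2\le2D(u)$.*

*Proof.* (a) We have $|k_j|^2+\|\nabla_yv_j\|_\Sigma^2\le D_{k_j}(v_j)+C$. Apply Rellich's theorem and weak lower semicontinuity.

(b) For real $k$, the map $v\mapsto v-(0,ik\mathfrak Bv_1)$ is an isomorphism $V_0\to V_k$. The pullback of $a_k$ is represented on $V_0$ by an operator $P(k)+Q(k)$, where both terms are polynomials in $k$. The term $P(k)$ comes from the Dirichlet integral. It is invertible for real $k$, hence on a connected complex neighbourhood of $\mathbb R$. The term $Q(k)$ comes from $S$ and is compact.

For large real $k$ the form is coercive, so $P(k)+Q(k)$ is invertible. By the analytic Fredholm theorem, the real $k$ at which it is not invertible have no accumulation point. They include the compact set $K$.

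(c) Here $\Sigma$ is an interval and $\partial_yv_\perp=-ik\cdot v_\parallel$. Hence
$$
|\langle Sv,v\rangle_\Sigma|\le C\|v_\perp\|_\Sigma\|v_1\|_\Sigma\le C|k|\,\|\nabla_kv\|_\Sigma^2.\qquad\blacksquare
$$

Let $\mathcal T$ be the space of complex divergence-free fields in $C_c^\infty(\mathbb R^d\times\Sigma)$. For $\varphi\in\mathcal T$ we have $\hat\varphi(k)=\int e^{-ik\cdot x}\varphi\,dx\in V_k$. Let $H_k$ be the closure of $\{\hat\varphi(k):\varphi\in\mathcal T\}$ in $L^2(\Sigma)$, and let $P_k$ be the orthogonal projection onto $H_k$.

If $f\perp H_k$, then $e^{ik\cdot x}f$ is a gradient by de Rham's theorem. Thus $ik_jf=\nabla_kf_j$ for $j\le d$. It follows that
$$
f=\nabla_kq+\xi,\qquad q\in H^1(\Sigma),\qquad \xi\in\mathbb C^d\times\{0\},\qquad \xi=0\text{ if }k\ne0. \tag{5}
$$
Indeed, if $k_j\ne0$ take $q=f_j/(ik_j)$. If $k=0$, then $f_\parallel$ is constant and $f_\perp$ is a gradient in $y$.

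For $k\in K$, Lemma 1(c) shows that $k\ne0$ or $d=1$. In either case the fields (5) are orthogonal to $V_k$. Therefore $N_k\subset H_k$.

The next lemma says that an energy-critical mode is never a neutral mode of the linearized equation. See [1] for a related discussion of plane flows. The proof uses a wave-flux identity of Eliassen–Palm type [5].

**Lemma 2.** *For $k\in K$, the space $N_k$ contains no eigenvector of $P_kJ_k$.*

*Proof.* Let $v\in N_k$ be an eigenvector. By antisymmetry its eigenvalue is $-i\omega$ with $\omega$ real. By (5),
$$
i\omega v+J_kv+\nabla_kq+\xi=0. \tag{6}
$$
We show that $\langle Sv,v\rangle_\Sigma=0$. This gives $D_k(v)=\|\nabla_kv\|_\Sigma^2>0$, a contradiction.

*Case* (P). Put $s=v_\perp\cdot\nabla W$ and $\sigma=\omega+k_1W$. Then $\langle Sv,v\rangle_\Sigma=\int_\Sigma\operatorname{Re}(v_1\bar s)$, and (6) reads
$$
i\sigma v+\tfrac12(se_1-v_1\nabla W)+\nabla_kq+\xi=0. \tag{7}
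$$

Suppose $k_1=0$. Multiply the first component by $\bar v_1$, integrate, and take real parts. The term with $\xi$ vanishes, since $\xi\ne0$ forces $d=1$ and then $\int v_1=0$. We obtain $\int\operatorname{Re}(v_1\bar s)=0$.

Suppose $k_1\ne0$, so that $\xi=0$. Take the pointwise product of (7) with $\bar v$ and take the real part. Since $\nabla_k\cdot v=0$, this gives
$$
\operatorname{div}_y\operatorname{Re}(q\bar v_\perp)=\operatorname{Re}(\nabla_kq\cdot\bar v)=0. \tag{8}
$$
The field $q\bar v_\perp$ lies in $W_0^{1,1}(\Sigma)$. Testing (8) with $C^1$ functions of $W$ therefore gives $\int g(W)\operatorname{Re}(q\bar s)=0$ for every continuous $g$.

Now multiply the first component of (7) by $\bar s$ and take the imaginary part:
$$
\sigma\operatorname{Re}(v_1\bar s)+k_1\operatorname{Re}(q\bar s)=0.
$$
Choose $g(W)=\sigma/(\sigma^2+\tau)$ and let $\tau\downarrow0$. This gives $\int_{\{\sigma\ne0\}}\operatorname{Re}(v_1\bar s)=0$. The set $\{\sigma=0\}$ is a level set of $W$, so $s=0$ almost everywhere on it. This settles case (P).

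*Case* (S). Rotations about the axis preserve $N_k$ and commute with $P_kJ_k$. We may therefore assume that $q$ and the cylindrical components of $v$ are proportional to $e^{im\theta}$. We have
$$
Sv\cdot\bar v=\operatorname{Re}\big[(W'v_1-2\beta r^{-2}v_\theta)\bar v_r\big].
$$
If $k=m=0$, incompressibility gives $v_r=0$ and we are done.

Otherwise $\xi=0$. Since $|v|^2$ is independent of $\theta$, identity (8) again follows from (6). With the boundary condition it gives $\operatorname{Re}(q\bar v_r)=0$. Put $\sigma=\omega+kW+m(\alpha+\beta r^{-2})$. The azimuthal and axial components of (6) are
$$
i\sigma v_\theta+(2\alpha+\beta r^{-2})v_r+\frac{im}{r}q=0,\qquad i\sigma v_1+\tfrac12W'v_r+ikq=0 .
$$
Multiplying by $\bar v_r$ and taking imaginary parts gives $\sigma\operatorname{Re}(v_\theta\bar v_r)=\sigma\operatorname{Re}(v_1\bar v_r)=0$. Since $\sigma$ is analytic, we are done unless $\sigma\equiv0$.

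If $\sigma\equiv0$, then $kW'=2m\beta r^{-3}$. Eliminating $q$ gives $gv_r=0$, where
$$
g=k(2\alpha+\beta r^{-2})-\frac{mW'}{2r}.
$$
If $k\ne0$, then $\beta\neq0$ because rigid motions are excluded, and $kg=2\alpha k^2+\beta k^2r^{-2}-\beta m^2r^{-4}\not\equiv0$. If $k=0$, then $m\ne0$ and $\beta=0$, so $W'\not\equiv0$ and again $g\not\equiv0$. By analyticity, $v_r=0$ almost everywhere. ∎

## 3. Three inequalities for a fixed velocity field

For a bounded, compactly supported field $\varphi$ on $\mathbb R^d\times\Sigma$, define the local average
$$
u_\varphi(x)=\int_{\mathbb R^d\times\Sigma}u(x+z,y)\cdot\overline{\varphi(z,y)}\,dz\,dy,\qquad x\in G.
$$
We use the same notation for matrix fields. Let $M=\Delta-R_*S+R_*J$. This is the formal adjoint of the linear part of (1) at $R=R_*$.

**Lemma 3.** *There are $\varphi_1,\dots,\varphi_N\in\mathcal T$ and real numbers $\gamma_1,\dots,\gamma_N$, depending only on $U,\Sigma,\Lambda$, such that for all $u\in V$,*
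$$
\|u\|^2\le\int_G2\sum_j\gamma_j\operatorname{Re}\big(u_{M\varphi_j}\overline{u_{\varphi_j}}\big)\,dx+CD(u). \tag{9}
$$

*Proof.* For $\varphi\in\mathcal T$ put
$$
f_\varphi(k,v)=2\operatorname{Re}\Big[\langle v,\widehat{M\varphi}(k)\rangle_\Sigma\,\overline{\langle v,\hat\varphi(k)\rangle_\Sigma}\Big].
$$
Let $\mathcal F$ be the real span of these functions. Each $f\in\mathcal F$ is continuous and bounded on $\mathbb R^d\times\{\|v\|_\Sigma\le1\}$. For $v\in N_k$ we have $a_k(v,\hat\varphi(k))=0$, so
$$
\langle v,\widehat{M\varphi}(k)\rangle_\Sigma=-R_*\langle P_kJ_kv,\hat\varphi(k)\rangle_\Sigma. \tag{10}
$$

*Step 1: for each $k\in K$, some $f\in\mathcal F$ is positive definite on $N_k$.* The restrictions $f(k,\cdot)|_{N_k}$ form a linear space of Hermitian forms. Suppose it misses the open cone of positive definite forms. By separation, it is then annihilated, under the trace pairing, by a nonzero positive semidefinite operator on $N_k$. Diagonalizing this operator gives linearly independent $v^1,\dots,v^p\in N_k$, with $p\ge1$, such that $\sum_if_\varphi(k,v^i)=0$ for all $\varphi\in\mathcal T$.

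Put $w^i=P_kJ_kv^i$. By (10) and density, the self-adjoint operator
$$
z\mapsto\sum_i\big(\langle z,v^i\rangle_\Sigma\,w^i+\langle z,w^i\rangle_\Sigma\,v^i\big)
$$
on $H_k$ has zero quadratic form, so it vanishes. If $z$ is orthogonal to all the $v^i$, it follows that $z$ is orthogonal to all the $w^i$. The span of the $v^i$ is thus invariant under $P_kJ_k$, and it contains an eigenvector. This contradicts Lemma 2.

*Step 2: some $f\in\mathcal F$ satisfies $f\ge2$ on $\mathcal N$.* Since $\mathcal N$ is compact, a function from Step 1 remains positive on the fibres of $\mathcal N$ over a neighbourhood of $k$. A partition of unity gives finitely many continuous $\zeta_i\ge0$ on $K$ and $f_i\in\mathcal F$ with $\sum\zeta_if_i>0$ on $\mathcal N$.

Approximate $\sqrt{\zeta_i}$ uniformly on $K$ by real polynomials $p_i$, so that $\sum p_i^2f_i>0$ on $\mathcal N$. This sum belongs to $\mathcal F$, because $p(k)^2f_\varphi=f_{p(-i\nabla_x)\varphi}$. Multiply it by a large constant.

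*Step 3: $1\le f(k,v)+CD_k(v)$ for all $k\in\Lambda$ and all $v\in V_k$ with $\|v\|_\Sigma=1$.* Otherwise there are such pairs $(k_j,v_j)$ with $f(k_j,v_j)+jD_{k_j}(v_j)<1$. Since $f$ is bounded, $D_{k_j}(v_j)\to0$. Lemma 1(a) yields a point of $\mathcal N$ at which $f\le1$, contradicting Step 2.

The Fourier transform of $u_\varphi$ on $G$ is $\langle\hat u(k),\hat\varphi(k)\rangle_\Sigma$. So (9) follows from Step 3 by homogeneity and Plancherel's theorem. ∎

Fix $\ell\ge1$ such that all the $\varphi_j$ are supported in $\{|x|\le\ell\}$.

The next lemma says that when $D(u)$ is small, energy production balances dissipation locally as well as globally.

**Lemma 4.** *There is $C_0>0$, depending only on $U,\Sigma,\Lambda$, with the following property. Let $\chi\in C^\infty(G)$ satisfy $0\le\chi\le1$ and $|\nabla\chi|+|\nabla^2\chi|\le h$. Then for all $u\in V$,*
$$
\int_\Omega\chi|u|^2\le-C_0\int_\Omega\chi\,Su\cdot u+Ch\|\nabla u\|^2+CD(u)^{1/2}\|\nabla u\|.
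$$

*Proof.* We first construct $v\in V$ with
$$
\|\nabla(v-\chi u)\|\le Ch\|\nabla u\|+CD(u)^{1/2}. \tag{11}
$$
If $d=1$, take $v=\chi u-(0,\chi'\mathfrak Bu_1)$.

If $d=2$, let $w=u-u^\flat$. The field $\int_\Sigma w_\parallel\,dy$ is divergence-free on $G$ and has frequencies $|k|>k_0$. It therefore equals $\nabla_x^\perp g$ for some $g$ with $\|g\|_{H^2(G)}\le C\|\nabla u\|$. Fix $\zeta\in C_c^\infty(\Sigma)$ with integral one, and put $\tilde w=w-(\zeta\nabla_x^\perp g,0)$. Then $\tilde w\in V$ and $\int_\Sigma\tilde w_\parallel\,dy=0$. Hence
$$
v=\chi\tilde w-\big(0,\mathfrak B(\nabla\chi\cdot\tilde w_\parallel)\big)+\big(\zeta\nabla_x^\perp(\chi g),0\big)
$$
belongs to $V$. We have
$$
v-\chi u=-\chi u^\flat+\big(\zeta g\nabla_x^\perp\chi,\,-\mathfrak B(\nabla\chi\cdot\tilde w_\parallel)\big),
$$
so (11) follows from Lemma 1(c).

Now write $a(u,\chi u)=a(u,v)+a(u,\chi u-v)$. By (4) and (11),
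$$
|a(u,\chi u)|\le Ch\|\nabla u\|^2+CD(u)^{1/2}\|\nabla u\|.
$$
On the other hand,
$$
a(u,\chi u)=\int_\Omega\chi\big(|\nabla u|^2+R_*Su\cdot u\big)+O(h\|\nabla u\|^2).
$$
Poincaré's inequality in $y$ gives $\int\chi|u|^2\le C\int\chi|\nabla u|^2$, which completes the proof. ∎

For $u\in L^2(\Omega)$ define the local energy
$$
e[u](x)=\int_{|z|\le\ell}\|u(x+z)\|_\Sigma^2\,dz.
$$

**Lemma 5.** *For $L\ge\ell$ put $m_L[u]=\int_G\sup_{|z|\le2L}e[u](x+z)\,dx$. Then $m_L[u]\le C_L\|u\|^2$. If $d=1$ and $u\in V$, then*
$$
m_L[u]\le C\|u\|^2+C_LD(u),
$$
*where $C$ is independent of $L$.*

*Proof.* The supremum is at most $\int_{|z|\le3L}\|u(x+z)\|_\Sigma^2\,dz$. Fubini's theorem gives the first bound.

Let $d=1$ and $K=\{k_1,\dots,k_p\}$. Split $u=u^0+u^1+\dots+u^p$ into pieces with disjoint sets of frequencies, so that $u^i$ has frequencies in $|k-k_i|<1/L$ for $i\ge1$, and $u^0$ has frequencies at distance at least $1/L$ from $K$. Lemma 1(a) gives $\|u^0\|^2\le C_LD(u)$, so the first bound handles $u^0$.

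For $i\ge1$ and an interval $I$ of length $6L$, apply the fundamental theorem of calculus to $\|e^{-ik_ix}u^i\|_\Sigma^2$:
$$
\sup_I\|u^i\|_\Sigma^2\le\frac2L\int_I\|u^i\|_\Sigma^2+L\int_I\|(\partial_x-ik_i)u^i\|_\Sigma^2 .
$$
Take $I=[x-3L,x+3L]$ and integrate over $x\in G$. The result is at most $18\|u^i\|^2$. Hence $m_L[u^i]\le36\ell\|u^i\|^2$. Finally, $m_L[u]\le(p+1)\sum_i m_L[u^i]$. ∎

## 4. The main estimate

Consider the equation at $R=R_*$ with an additional stress $F$:
$$
\frac d{dt}\langle u,\varphi\rangle=-a(u,\varphi)-R_*\langle Ju,\varphi\rangle+\langle u\otimes u+F,\nabla\varphi\rangle. \tag{12}
$$
The test fields are those of §1.1. Equation (1) is the case $F=(R-R_*)(U\otimes u+u\otimes U)$.

**Proposition 6.** *There are $T\ge1$ and $C_*$, depending only on $U,\Sigma,\Lambda$, with the following property. Let $u\in L^\infty(0,T;L^2)\cap L^2(0,T;V)$ solve* (12) *with $F\in L^2((0,T)\times\Omega)$. Put $\eta(t)=\sin^2(\pi t/T)$. Then*
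$$
\int_0^T\eta\|u\|^2\,dt\le\frac1{16}\int_0^T\|u\|^2\,dt+C_*\int_0^T\big(D(u)+\|F\|^2\big)\,dt. \tag{13}
$$

The inequality is homogeneous although the equation is not, and no bound on the size of $u$ is assumed.

*Proof.* Put
$$
\mathcal E=\int_0^T\|u\|^2\,dt,\qquad \mathcal D=\int_0^T\big(D(u)+\|F\|^2\big)\,dt.
$$
We will choose five parameters, in this order:
$$
\lambda\le1,\qquad T\ge1,\qquad \delta\le1,\qquad L\ge\ell,\qquad \kappa\le1.
$$
Constants without subscripts are independent of all five. If $\mathcal D>\kappa\mathcal E$, then (13) holds with $C_*=1/\kappa$. So we assume
$$
\mathcal D\le\kappa\mathcal E,
$$
and prove that $\int\eta\|u\|^2\le\mathcal E/16$. By (4), $\int_0^T\|\nabla u\|^2\le C\mathcal E$.

**Step 1: the region of small amplitude.** Define
$$
e(x,t)=e[u(t)](x)+e[F(t)](x),\qquad \bar e(x)=\int_0^Te(x,t)\,dt,\qquad B=\{x\in G:\bar e(x)>\lambda^2\}.
$$
The function $\bar e$ is continuous, and $\int_G\bar e\le C\mathcal E$.

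Let $b_j=u_{\varphi_j}$. Test (12) with a translate of $\varphi_j$, periodized in the compact directions of $G$. This field is admissible, because a compactly supported divergence-free field has zero integral and zero flux. We find that $b_j(x,\cdot)$ is absolutely continuous, with
$$
\partial_tb_j=u_{M\varphi_j}+(u\otimes u)_{\nabla\varphi_j}+F_{\nabla\varphi_j}. \tag{14}
$$
The terms satisfy
$$
|b_j|+|u_{M\varphi_j}|\le Ce^{1/2},\qquad |(u\otimes u)_{\nabla\varphi_j}|\le Ce,\qquad |F_{\nabla\varphi_j}|\le Ce[F]^{1/2}.
$$
Each $t$ lies in a unit interval $I\subset[0,T]$. For $x\notin B$ we therefore have
$$
|b_j(x,t)|\le\int_I\big(|b_j|+|\partial_tb_j|\big)\le C\big(\bar e(x)^{1/2}+\bar e(x)\big)\le C\lambda. \tag{15}
$$

Let $\Gamma(x,t)$ be the integrand in (9). By (14),
$$
\Gamma=\partial_t\sum_j\gamma_j|b_j|^2-2\sum_j\gamma_j\operatorname{Re}\big[(u\otimes u+F)_{\nabla\varphi_j}\,\bar b_j\big].
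$$
Multiply by $\eta$ and integrate over $(G\setminus B)\times(0,T)$. The set $B$ does not depend on $t$, so we can integrate the first term by parts in time. Using (15) for the cubic term and Cauchy–Schwarz for the term with $F$, we get
$$
\Big|\int_0^T\!\!\int_{G\setminus B}\eta\,\Gamma\Big|\le C\big(T^{-1}+\lambda+\kappa^{1/2}\big)\mathcal E.
$$
On $B$ we use $|\Gamma|\le Ce[u]$. Lemma 3 now gives
$$
\int_0^T\eta\|u\|^2\le C\int_0^T\!\!\int_B\eta\,e[u]+C\big(T^{-1}+\lambda+\kappa^{1/2}\big)\mathcal E. \tag{16}
$$

**Step 2: a slowly varying weight covering $B$.** Let $B_L$ be the set of points within distance $2L$ of some point of $B$, and put $\mu=|B_L|^{1/2}$. By the definition of $B$,
$$
\lambda^2\mu^2\le\int_0^T\big(m_L[u]+m_L[F]\big)\,dt.
$$
For $\kappa$ small in terms of $L$, Lemma 5 therefore gives
$$
\mu\le C\lambda^{-1}\mathcal E^{1/2}\quad(d=1),\qquad \mu\le C_L\lambda^{-1}\mathcal E^{1/2}\quad(d=2). \tag{17}
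$$

Fix a Schwartz function $\rho\ge0$ on $\mathbb R^d$ with integral one and with Fourier transform supported in the unit ball. Define
$$
\chi(x)=\int_{\mathbb R^d}\rho(z)\,\mathbf 1_{B_L}(x-Lz)\,dz.
$$
Then $0\le\chi\le1$, and $\chi$ has frequencies $|k|\le1/L$. For $j=0,1,2$,
$$
\|\nabla^j\chi\|_\infty\le CL^{-j},\qquad \|\nabla^j\chi\|_{L^2(G)}\le CL^{-j}\mu. \tag{18}
$$

Within distance $\ell$ of any point of $B$ we have $\chi\ge\int_{|z|\le1}\rho>0$. Hence $\int_Be[u]\le C\int_\Omega\chi|u|^2$. Combining (16) with Lemma 4 gives
$$
\int_0^T\eta\|u\|^2\le C\Big|\int_0^T\!\!\int_\Omega\eta\chi\,Su\cdot u\Big|+C\big(T^{-1}+\lambda+L^{-1}+\kappa^{1/2}\big)\mathcal E. \tag{19}
$$

**Step 3: a localized background field.** Let $U^\circ=U-\overline We_1$, where $\overline W$ is the mean of $W$ over $\Sigma$. Choose a field $\psi\in C_c^\infty(\Sigma;\mathbb R^n)$ with
$$
\psi_\parallel=\psi_1e_1,\qquad\int_\Sigma\psi_1=0,\qquad \operatorname{div}_y\psi_\perp=0,\qquad \|\psi-U^\circ\|_{L^4(\Sigma)}\le\delta.
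$$
In case (P) take $\psi_\perp=0$. In case (S) take $\psi_\perp$ to be $U_\perp$ times a radial cutoff. Set
$$
\Phi=\chi\psi-(0,\partial_1\chi\,\mathfrak B\psi_1),\qquad Z=\Phi-\chi U^\circ.
$$
Then $\Phi\in V$ and $\int_\Sigma\Phi_\parallel\,dy=0$, so $\Phi$ is an admissible test field. By (18), there is $C_\delta\ge1$ such that, with $\delta'=\delta+C_\delta/L$,
$$
\sup_x\|Z(x)\|_{L^4(\Sigma)}\le\delta',\qquad\|Z\|\le C\delta'\mu,\qquad\|\Phi\|\le C(1+\delta')\mu,\qquad\|\nabla\Phi\|\le C_\delta\mu. \tag{20}
$$

Integrating by parts in the term containing $Z$, we have
$$
\langle u\otimes u,\nabla\Phi\rangle=\int_\Omega\chi\,Su\cdot u+\int_\Omega(u\cdot\nabla\chi)(u\cdot U^\circ)-\langle u\cdot\nabla u,Z\rangle.
$$
The second term on the right is $O(L^{-1}\|u\|^2)$. For the third, use Hölder's inequality and the embedding $H^1_0(\Sigma)\subset L^4(\Sigma)$ at each $x$. This bounds it by $C\delta'\|\nabla u\|^2$. Thus
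$$
\Big|\int_0^T\!\!\int_\Omega\eta\chi\,Su\cdot u\Big|\le|\mathcal I|+C\delta'\mathcal E,\qquad \mathcal I=\int_0^T\eta\,\langle u\otimes u,\nabla\Phi\rangle\,dt. \tag{21}
$$

**Step 4: the momentum balance.** Test (12) with $\eta\Phi$:
$$
\mathcal I=\int_0^T\Big(-\eta'\langle u,\Phi\rangle+\eta\,a(u,\Phi)+\eta R_*\langle Ju,\Phi\rangle-\eta\langle F,\nabla\Phi\rangle\Big)dt. \tag{22}
$$

*Suppose $d=2$.* Take $L\ge1/k_0$, so that $\Phi$ has frequencies $|k|\le k_0$. The coefficients in (22) do not depend on $x$, so we may replace $u$ by $u^\flat$ there. Lemma 1(c), (17) and (20) give
$$
|\mathcal I|\le C_\delta\,\mu\,T^{1/2}\mathcal D^{1/2}\le C_{\lambda,T,\delta,L}\,\kappa^{1/2}\mathcal E. \tag{23}
$$

*Suppose $d=1$.* Now $k=0$ may be critical. We use instead that $U\cdot\nabla U$ is a gradient: it is zero in case (P), and it equals $-r^{-1}(\alpha r+\beta/r)^2e_r$ in case (S). Consequently
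$$
JU^\circ=\tfrac32\,U\cdot\nabla U-\tfrac14\nabla|U^\circ|^2=\nabla\Pi
$$
for a Lipschitz function $\Pi(y)$. Since $J$ is antisymmetric and $\langle u,\nabla(\chi\Pi)\rangle=0$,
$$
\langle Ju,\chi U^\circ\rangle=\big\langle u,\ \Pi\nabla\chi-(U\cdot\nabla\chi)U^\circ\big\rangle.
$$
With (18) and (20), this gives $|\langle Ju,\Phi\rangle|\le C\delta'\mu\|\nabla u\|$. By (4) we also have $|a(u,\Phi)|\le C_\delta\,\mu D(u)^{1/2}$. Insert these bounds in (22), and then use (17):
$$
\begin{aligned}
|\mathcal I|&\le\big(CT^{-1}+C\delta'+C_\delta\kappa^{1/2}\big)\,\mu\,T^{1/2}\mathcal E^{1/2}\\
&\le\big(C\lambda^{-1}T^{-1/2}+C\lambda^{-1}T^{1/2}\delta'+C_{\lambda,T,\delta}\,\kappa^{1/2}\big)\mathcal E.
\end{aligned} \tag{24}
$$

**Step 5: choice of parameters.** In both cases, (19), (21), (23) and (24) give
$$
\int_0^T\eta\|u\|^2\le\Big[C\lambda+\frac{C}{\lambda T^{1/2}}+\frac{CT^{1/2}\delta}{\lambda}+\frac{C_\delta T^{1/2}}{\lambda L}+C_{\lambda,T,\delta,L}\,\kappa^{1/2}\Big]\mathcal E.
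$$
Choose $\lambda,T,\delta,L,\kappa$ in turn so that each of the five terms is at most $1/80$. The choices depend only on $U,\Sigma,\Lambda$. ∎

## 5. Proofs of the main results

### Proof of the theorem

Let $\varepsilon=|R-R_*|\le\varepsilon_0$, with $\varepsilon_0\le1$ to be fixed, and put $E(t)=\|u(t)\|^2$. Call $s$ *admissible* if (2) holds from time $s$. For admissible $s$ and all $t\ge s$,
$$
E(t)+2\int_s^tD(u)\le E(s)+C_1\varepsilon\int_s^tE. \tag{25}
$$
By Gronwall's inequality, $E(t)\le e^{C_1\varepsilon(t-s)}E(s)$.

Take $\varepsilon_0$ so small that $e^{C_1\varepsilon_0T}\le2$. Since almost every time is admissible,
$$
\tfrac12E(s+T)\le E(t)\le2E(s)\qquad\text{for almost every }t\in(s,s+T).
$$
Apply Proposition 6 on $(s,s+T)$. We have $\|F\|\le C\varepsilon\|u\|$ and $\int_0^T\eta=T/2$. Using (25) to bound $\int D(u)$, we obtain
$$
\frac T4E(s+T)\le\frac T8E(s)+\frac{C_*}2\big(E(s)-E(s+T)\big)+C\varepsilon E(s).
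$$
Decrease $\varepsilon_0$ so that the last term is at most $TE(s)/16$. Then
$$
E(s+T)\le\nu E(s),\qquad \nu=\frac{3T+8C_*}{4T+8C_*}<1.
$$

For almost every $s>0$, all the times $s+jT$ with $j\ge0$ are admissible. Iterate along them, and let $s\downarrow0$. This gives
$$
E(t)\le e^{C_1\varepsilon T}\min\{1,\nu^{t/T-1}\}\,E(0).
$$
For $R\le R_*$ we also have $E(t)\le E(0)$ directly from (2). This proves (3) when $|R-R_*|\le\varepsilon_0$.

If $0\le R\le R_*-\varepsilon_0$, then
$$
\|\nabla u\|^2+R\langle Su,u\rangle\ge\frac{\varepsilon_0}{R_*}\|\nabla u\|^2, \tag{26}
$$
and (3) follows from (2) by the classical energy argument. When $\Lambda=\mathbb R^d$, none of the constants depends on $G$. ∎

### Proof of the corollary

Define
$$
\mathcal R(v;\varphi)=\int_\Omega\nabla v:\nabla\varphi+\big((RU-c'e_1+v)\cdot\nabla v+Rv\cdot\nabla U\big)\cdot\varphi .
$$
We first show that, for $v\in V$,
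$$
\|\nabla v\|\le Cf,\qquad\text{where } f=\sup\{|\mathcal R(v;\varphi)|:\varphi\in V,\ \|\nabla\varphi\|\le1\}. \tag{27}
$$
For $R\le R_E-\varepsilon_0$, take $\varphi=v$ and use (26).

For $\varepsilon=|R-R_E|\le\varepsilon_0$, taking $\varphi=v$ gives $D(v)\le C\varepsilon\|v\|^2+f\|\nabla v\|$. By the Riesz representation theorem, $v(x-c't,y)$ solves (12) with a stress satisfying $\|F\|\le f+C\varepsilon\|v\|$. Its norms are constant in time, so Proposition 6 gives $\|v\|^2\le C(D(v)+\|F\|^2)$. These two bounds and (4) prove (27), after decreasing $\varepsilon_0$ once more.

We finish with a Saint-Venant argument, as in [14]. Choose cutoffs $\chi_j$, uniformly bounded in $C^2$, equal to $1$ for $|x|\le j$ and to $0$ for $|x|\ge j+1$. For any zero-flux field $v$, put $v^{(j)}=\chi_jv-(0,\chi_j'\mathfrak Bv_1)$. Let $Y(j)=\int_{|x|<j}|\nabla u|^2$.

For $\varphi\in V$ we have $\mathcal R(u;\varphi^{(j)})=0$. The integrands of $\mathcal R(u^{(j)};\varphi)$ and $\mathcal R(u;\varphi^{(j)})$ agree outside $\{j<|x|<j+1\}$. Sobolev's inequality and the uniform local bound on $u$ therefore give
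$$
|\mathcal R(u^{(j)};\varphi)|\le C_{u,c'}\big(Y(j+1)-Y(j)\big)^{1/2}\|\nabla\varphi\|.
$$
By (27), $Y(j)\le C_{u,c'}(Y(j+1)-Y(j))$. So $Y$ either vanishes identically or grows exponentially. Since $Y(j)=O(j)$, we conclude that $u=0$. ∎
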